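\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bdry}{\partial}
\newcommand{\cut}{\backslash}
\DeclareMathOperator{\gen}{gen}

\begin{document}
\title{Knots with lens space surgeries have bounded tunnel number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a knot in $S^3$ with a lens space surgery has tunnel number less than $3000$. This is the genus one case of a conjecture of Baker, Gordon and Luecke, that the tunnel number of a knot is bounded in terms of the Heegaard genus of any non-trivial surgery on it. It is also a weak form of the Berge Conjecture, which is equivalent to the statement that the tunnel number is at most $1$. The same bound holds for every knot of order $k$ in a lens space that has a rational Seifert surface $Q$ with $-\chi(Q)\le k-4$.
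\end{abstract}

\maketitle

\section{Introduction}

Suppose that a non-trivial Dehn surgery on a knot $K'\subset S^3$ produces $M$, and write $K\subset M$ for the dual knot. The two knots have the same exterior, hence the same tunnel number $t(K')=t(K)$, and $M$ has Heegaard genus at most $t(K')+1$. One would like an inequality in the other direction.

Baker, Gordon and Luecke obtained such inequalities for hyperbolic knots and non-integral surgeries, by bounding the bridge number of $K$. In \cite{BGL1} they show that $t(K')\le2$ if the surgery has distance at least $3$ from the meridian and $M$ has Heegaard genus $2$ and no incompressible surface of genus $2$. In \cite{BGL2} they bound $t(K')$ linearly in the Heegaard genus of $M$, for any non-integral slope that is not a boundary slope. They propose the following for all knots and all slopes.

\begin{conj}[{\cite[Conjecture 1.11]{BGL2}}]\label{conj}
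There is a function $w$ such that $t(K')\le w(g)$ whenever a non-trivial surgery on $K'\subset S^3$ has Heegaard genus $g$.
\end{conj}

For integral surgeries the bridge number of $K$ can be unbounded, already when $g=2$ \cite{BGL3}, so a different approach is needed. The first open case is $g=1$, that of lens spaces. Here the Berge Conjecture \cite{Be} predicts that $K'$ is doubly primitive, and so has tunnel number at most one. Conversely, Li, Moriah and Pinsky \cite{LMP} proved the Berge Conjecture for knots of tunnel number one. The conjecture is therefore equivalent to the inequality $t(K')\le1$.

Let $h$ be the genus of $K'$ and $p$ the order of the lens space. The Berge Conjecture holds when $p\ge4h-1$, by Baker \cite{Ba}, and when $h\le5$, by Schmalian and Sivek \cite{SS}. In general $K'$ has the knot Floer homology of a Berge knot \cite{Gr} and is fibered \cite{Ni}, which gives $t(K')\le2h$. We know of no earlier bound on $t(K')$ that is independent of the knot.

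\begin{thm}\label{thm:main}
If a knot $K'\subset S^3$ has a lens space surgery, then $t(K')<3000$. In particular, Conjecture~\ref{conj} holds for $g=1$.
\end{thm}

\begin{cor}
If $K'\subset S^3$ has a lens space surgery, then its group is generated by $3000$ elements, and every Dehn surgery on $K'$ has Heegaard genus at most $3000$.
\end{cor}

Theorem~\ref{thm:main} follows from a statement about knots in lens spaces. Let $K$ have order $k$ in $H_1(M)$. A \emph{rational Seifert surface} for $K$ is a connected oriented surface, properly embedded in the exterior of $K$, whose boundary consists of coherently oriented curves meeting a meridian $k$ times in total.

\begin{thm}\label{thm:lens}
Let $K$ be a knot of order $k$ in a lens space $M$. If $K$ has a rational Seifert surface $Q$ with $-\chi(Q)\le k-4$, then $t(K)<3000$.
\end{thm}

For example, this applies to a knot of genus $h$ in any integral homology sphere that has a lens space surgery of order $p\ge2h+3$. Baker's theorem requires $-\chi(Q)$ to be less than about $k/2$. The difficulty in Theorem~\ref{thm:lens} is that $-\chi(Q)/k$ may be arbitrarily close to $1$, as it is for many Berge knots.

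\begin{remark}
We have not tried to optimize the constant, and we see no way to bring it down to $1$ by this method. We do not bound the bridge number of $K$, and we do not prove Conjecture~\ref{conj} for $g\ge2$.
\end{remark}

\subsection{Sketch of the argument for Theorem~\ref{thm:lens}}

As in \cite{GT,Ba}, we put $K$ in thin position and intersect $Q$ with level tori. The thick and thin levels cut the exterior into handlebodies, so we get a tunnel system by drilling enough arcs to cut these levels into disks. We drill along the edges of the graph of intersection. The point is that one tunnel accounts for an edge together with all edges that are, or later become, parallel to it in either surface.

The drilled edges gather the vertices into blocks. We aim to remove every block that is a disk or a compressible annulus. Planarity provides such a block whose outgoing edges cost at most nine tunnels, and we must show that boundedly many steps of this kind suffice.

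Progress is measured in $Q$. We begin with four tunnels, chosen so that the remaining part $Q_0$ of $Q$ has $n=-\chi(Q_0)$ as small as possible. Scharlemann cycles (section~\ref{sec:sch}) and this extremal choice show that each block to be removed has more than $n$ outgoing edges. Apart from its annuli, $Q_0$ carries at most $3n$ families of parallel edges. So each step either uses up a definite fraction of these families, or uses up one of boundedly many curve classes on a fixed surface of genus at most $5$ (section~\ref{sec:blocks}). For this dichotomy the levels must meet $\bdry Q_0$ efficiently, which we arrange by a second thin position argument (section~\ref{sec:thin}). What is left at the end is close to a union of handlebodies glued along annuli, and its tunnel number is bounded directly (section~\ref{sec:annuli}).

The thin position arguments follow Gabai \cite{Ga}. Thinning a link relative to a thin knot, and the exceptional two-point component that this produces, appear in \cite{BGL3}. Step 1 of Lemma~\ref{lem:sch} is the $x$-face argument of Hayashi and Motegi \cite{HM}.

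\subsection{Notation}

Lens spaces exclude $S^3$ and $S^1\times S^2$. A ball counts as a handlebody, and $X\cut Y$ is $X$ cut along $Y$.

Let $X$ be a compact orientable $3$-manifold with no closed component. Write $\theta(X)$ for the least number of disjoint properly embedded arcs whose exterior is a union of handlebodies, and $\gen(X)$ for the sum of the genera of the components of $\bdry X$. Thus the tunnel number of a knot is $\theta$ of its exterior. Clearly:
\begin{itemize}
\item if $X'$ is obtained by drilling one arc from $X$, then $\theta(X)\le\theta(X')+1$ and $\gen(X')\le\gen(X)+1$;
\item if $X'$ is obtained by cutting $X$ along a disk, then $\theta(X)\le\theta(X')$ and $\gen(X')\le\gen(X)$.
\end{itemize}
If $X$ lies in a lens space and has connected complement, then each component of $X$ has connected boundary, and $b_1(X)=\gen(X)$.

We use two standard facts without comment. A two-sided incompressible surface cuts a handlebody into handlebodies. A connected surface with $\chi<0$ contains at most $-3\chi$ disjoint, pairwise non-parallel, essential arcs.

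\section{Thin position, bands, and the proofs of the theorems}\label{sec:setup}

\subsection{Levels and edges}

Fix $M$, $K$, $k$ and $Q$ as in Theorem~\ref{thm:lens}, so that
\begin{equation}\label{eq:hyp}
k+\chi(Q)\ge4 .
\end{equation}
Let $p=|H_1(M)|$ and let $E$ be the exterior of $K$. We take $\chi(Q)$ maximal, so $Q$ is incompressible. Since $k\ge3$, the knot does not lie in a ball, and $E$ is irreducible. If $Q$ is a disk, or $K$ is $1$-bridge with respect to a Heegaard torus, then $t(K)\le1$. We assume neither happens. When convenient we shrink the neighborhood of $K$, so that $k$ sheets of $Q$ meet along $K$ itself.

Sweep $M$ out by Heegaard tori, called \emph{levels}, and put $K$ in thin position once and for all. That is, $K$ minimizes among Morse embeddings the sum of its intersection numbers with levels, one level being taken between each two consecutive critical heights. An interval between consecutive critical heights is \emph{thick} if it has a maximum at the top and a minimum at the bottom, and \emph{thin} if the reverse holds. Its levels are called thick or thin accordingly.

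A \emph{level system} $F$ is a union of levels, one from each thick interval and each thin interval. In each component of $M\cut F$ the knot has only maxima or only minima. Hence $E\cut F$ is a union of handlebodies.

Let $T$ be a level transverse to $K$ and $Q$. The points of $T\cap K$ are the \emph{vertices}, and the arcs of $T\cap Q$ are the \emph{edges}. Since $\bdry Q$ is coherently oriented, the parity rule says that each edge joins two vertices at which $K$ crosses $T$ in opposite directions. So the graph is bipartite, and $k$ distinct edges meet each vertex.

An edge is \emph{trivial} if it cuts a disk from $Q$. A thin level has no trivial edge, since an outermost one would guide a thinning of $K$ \cite[Lemma 2.8]{BGL1}.

\subsection{Bands}\label{sec:bands}

A \emph{band} is a rectangle in $T\cap E$ that has two opposite sides on $\bdry E$ and meets $Q$ in a non-empty set of edges joining those sides. A \emph{band system} is a set of at most four disjoint bands in one thick or thin level, such that cutting $Q$ along all the edges in the bands leaves no disk component. The empty system is allowed.

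\emph{Among all band systems, for all levels and all surfaces isotopic to $Q$, fix one with the most edges.} Let $R$ be the union of its bands and $Z_0$ its set of edges, and put
\[
n=-\chi(Q)-|Z_0|\ge0 .
\]

Let $W_0$ be a regular neighborhood of $K\cup R$ that meets $Q$ in a regular neighborhood $C$ of $\bdry Q\cup Z_0$. Let $Q_0$ be the closure of $Q-C$, and let $L=\bdry Q_0$. Then $Q_0\cong Q\cut Z_0$ has no disk component, and $-\chi(Q_0)=n$. Hence no component of $L$ bounds a disk in $Q$, and none is null-homotopic in $E$.

Compress $\bdry W_0-L$ to the outside of $W_0$ as often as possible. As $Q$ is incompressible, the compressing disks can be chosen to miss it. Add the corresponding $2$-handles to $W_0$, along with any complementary balls, and call the result $W$. Put
\[
\Sigma=\bdry W,\qquad S=\Sigma\cut L,\qquad A_0=\overline{M-W}.
\]
The components of $L$ are essential in $\Sigma$, and
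\begin{equation}\label{eq:A0}
t(K)\le4+\theta(A_0),\qquad \gen(A_0)\le5 .
\end{equation}
The surface $S$ is incompressible in the exterior of $K\cup R\cup C$. On the outer side this holds by construction. The inner side is a compression body with $S$ as its negative boundary.

\subsection{Proofs of the theorems}

An annulus in a level is \emph{good} if its core bounds a disk in neither of the two solid tori bounded by that level.

\begin{defn}\label{def:annular}
Let $F$ be a level system and let $A\subset M$ be a compact $3$-dimensional submanifold with connected complement and with boundary transverse to $F$. We call $A$ \emph{nearly annular} if:
\begin{enumerate}
\item $A\cut F$ is a union of handlebodies;
\item $A$ meets each thin level of $F$ in good annuli;
\item $A$ meets each thick level of $F$ in a surface that can be cut along at most two arcs into disks and good annuli.
\end{enumerate}
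\end{defn}

The next two propositions are proved in sections~\ref{sec:blocks} and~\ref{sec:annuli}.

\begin{prop}\label{prop:reduce}
For some level system there is a nearly annular $A$ with $\gen(A)\le320$ and $t(K)\le319+\theta(A)$.
\end{prop}

\begin{prop}\label{prop:end}
If $A$ is nearly annular, then $\theta(A)\le8\gen(A)+2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:lens}]
The propositions give $t(K)\le319+8\cdot320+2=2881$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Torus knots, including the trivial knot, have tunnel number at most $1$. For any other knot, a lens space surgery has integral slope, by the Cyclic Surgery Theorem \cite{CGLS}. After reflecting, the slope is $p>0$. Greene \cite[Theorem 1.4]{Gr} proves that a non-trivial knot of genus $h$ whose $p$-surgery is a lens space satisfies
\[
2h-1\le p-2\sqrt{(4p+1)/5},
\]
unless it is the right-handed trefoil and $p=5$. As $h\ge1$, this forces $p\ge6$, and then $2h-1\le p-4$. The dual knot has order $p$, and a minimal genus Seifert surface for $K'$ is a rational Seifert surface for it. So Theorem~\ref{thm:lens} applies.
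\end{proof}

\section{Scharlemann cycles and small subsurfaces}\label{sec:sch}

In this section $T$ is a level, transverse to $K$ and $Q$, that has \emph{at most one trivial edge}. A subsurface $D\subset T$, with boundary disjoint from $K$ and transverse to $Q$, is \emph{small} if it is a disk or an annulus that is not good. An edge is \emph{internal} if it lies in $D$.

\begin{lemma}\label{lem:sch}
Let $x$ be a vertex in a small subsurface $D$, and cut $Q$ along the internal edges at $x$. At most one of the resulting components is a disk disjoint from $\bdry D$.
\end{lemma}

\begin{proof}
It suffices to show that each such disk $f$ contains a disk cut off by a trivial edge. Suppose that $f$ does not, and that $D$ has the fewest vertices among counterexamples.

\emph{Step 1: $f$ contains a Scharlemann cycle.} Label the vertices of $D$ by $0,\dots,m-1$ in order along $K$, starting at $x$. Since $f$ misses $\bdry D$, every edge in $f$ with an end in $D$ is internal. In particular the corners of $f$, that is, the arcs of $f\cap\bdry Q$, pass $x$ only at their ends. Give $x$ the label $0$ where it begins a corner and $m$ where it ends one. Then, going around $\bdry f$, the label increases along each corner and decreases along each edge.

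An internal edge in the interior of $f$ has different labels at its ends. So one of the two disks into which it divides $f$ again has labels decreasing along all its boundary edges. Repeating this, we reach such a disk $f_0$ with no internal edge in its interior. Each corner of $f_0$ raises the label by exactly $1$, so each edge lowers it by exactly $1$. Hence all the corners run along a single arc $\kappa\subset K$ that joins two vertices $y,z$ of $D$ and has interior disjoint from $D$. Let $r\le k$ be the number of corners. By assumption $r\ge2$.

\emph{Step 2: $r=k$.} If $D$ is an annulus, do surgery on one of its boundary curves, with the framing given by $T$. This curve misses $f_0\cup K$ and bounds a disk inducing the same framing. So the surgery produces $M\#(S^1\times S^2)$ and caps $D$ off to a disk. In either case, then, the edges of $f_0$ lie in a disk.

Let $D_0$ be the subdisk obtained from a regular neighborhood of those edges by filling in the holes. Remove any circles of $f_0\cap D_0$ by surgering $f_0$ along innermost subdisks of the holes. A regular neighborhood of $D_0\cup\kappa\cup f_0$ is now a punctured lens space of order $r$. Uniqueness of prime decompositions gives $r=p$. Since $r\le k\le p$, we have $r=k$.

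\emph{Step 3: the contradiction.} Now all $k$ edges at $y$ and at $z$ are edges of $f_0$. A regular neighborhood of their union in $T$ therefore has boundary disjoint from $Q$. Fill in its complementary disks in $D$ to get a small subsurface $D'$.

Cutting $Q$ along the $k$ edges at any one vertex gives a surface of Euler characteristic at least $4$, by \eqref{eq:hyp}. This surface has at least four disk components, and at least three of them contain no disk cut off by a trivial edge. If a disk that we filled in contained a vertex, it would thus be a counterexample with fewer vertices than $D$. So $y$ and $z$ are the only vertices in $D'$. By Steps 1 and 2 applied to $D'$, each of the three disks obtained by cutting along the edges at $y$ has $k$ corners. But there are only $2k$ corners in all.
\end{proof}

\begin{cor}\label{cor:curve}
Let $c\subset T$ be a simple closed curve that misses $K\cup Q$ and bounds a disk in one of the solid tori bounded by $T$. Then $c$ bounds a disk in $T$ containing no vertex.
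\end{cor}

\begin{proof}
Otherwise either the disk in $T$ bounded by $c$, or the annulus $T\cut c$, is a small subsurface that contains a vertex $x$ and has boundary disjoint from $Q$. All $k$ edges at $x$ are internal, and by \eqref{eq:hyp} they cut off at least four disks. This contradicts Lemma~\ref{lem:sch}.
\end{proof}

\begin{lemma}\label{lem:three}
If a small subsurface $D$ contains a vertex, then it contains one at which the internal edges form at most three classes of edges parallel in $D$.
\end{lemma}

\begin{proof}
Keep one internal edge from each class, and embed $D$ in a sphere. We get a bipartite graph with $v$ vertices and $e$ edges, and may assume $e>0$. Suppose it has $j$ disk faces. Each has at least four sides, except for at most two bigons containing components of $\bdry D$. So $2e\ge4j-4$, while $v-e+j\ge2$. Hence $e\le2v-2$, and some vertex has valence at most $3$.
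\end{proof}

\section{A second thin position}\label{sec:thin}

We now move $Q\cup\Sigma$ by ambient isotopies that fix $K\cup R$. Call $C$, $Q_0$ and $S$ the \emph{pages}. We keep $L$ and the pages in general position with respect to the height function. A height is \emph{regular} if it is not critical for $K$, $L$ or a page.

A \emph{monogon} at a regular level $T$ is a disk in a page bounded by an arc in $T$ (its \emph{level arc}) and an arc whose interior misses $T$ (its \emph{corner}), of one of two kinds. A \emph{$K$-monogon} lies in $C$ and has its corner on $K$. An \emph{$L$-monogon} lies in $Q_0$ or $S$ and has its corner on $L$. A monogon is \emph{high} or \emph{low} according as its corner is above or below $T$.

\begin{prop}\label{prop:position}
After an isotopy fixing $K\cup R$, there is a level system $F$, regular and disjoint from $R$, each of whose levels $T$ has the following properties.
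\begin{enumerate}
\item No arc of $T\cap C$ has both ends on $L$.
\item $T$ has no $K$-monogon.
\item Either $T$ has no $L$-monogon, or $T$ is thick and the corners of all its $L$-monogons lie on one component of $L$, which meets $T$ in just two points.
\end{enumerate}
\end{prop}

\begin{proof}
Call an arc of $T\cap C$ joining $L$ to $K$ a \emph{stub}. Condition (1) says that each point of $T\cap L$ has a stub. A \emph{configuration} consists of:
\begin{itemize}
\item a position of $Q\cup\Sigma$ in which (1) holds at every regular height;
\item a regular height in each thin interval;
\item a subinterval $[a,b]$ of each thick interval, with a high $K$-monogon at height $b$ and a low one at height $a$.
\end{itemize}

Configurations exist. Arrange that all the sheets of $Q$ lie below $K$ near each maximum and above $K$ near each minimum, and take $C$ narrow. Then $L$ has critical points only beside those of $K$ and beside the edges of $Z_0$. At each of them, the small disk under the maximum or over the minimum lies in $Q_0$. So (1) holds. Take $a$ and $b$ very close to the ends of the thick interval.

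The critical heights of $L$ divide each $[a,b]$ into subintervals. Record $|L\cap T|$ for one level in each of these subintervals, and for each chosen thin level. List these numbers in non-increasing order, and choose a configuration whose list is lexicographically least.

\smallskip
\emph{Pushes.} Let $\delta$ be an $L$-monogon at height $u$, say a high one. To \emph{push} across $\delta$, isotope its corner across $\delta$ to an arc just below height $u$ with a single maximum. Extend this to an ambient isotopy supported near $\delta$, which enlarges $C$ by a copy of $\delta$. No $K$-monogon is affected, as these are disjoint from $\delta$. Condition (1) is preserved. Indeed, points of $L$ off the corner keep their stubs, and the two new points at a height just under the new maximum are joined, in the enlarged $C$, to the old stubs at the ends of the corner.

Suppose that a high and a low $L$-monogon at the same height have corners with exactly one common end. Then we can push across both at once, replacing the union of the corners by a monotone arc. This too preserves (1), because at each height at most one point of $L$ has lost its old stub.

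A chosen thin level has no $L$-monogon, since a push would reduce the list. It has no $K$-monogon, since it has no trivial edge.

\smallskip
\emph{Thick intervals.} Let $J$ be a subinterval of $[a,b]$ on which $|L\cap T|$ is largest. The top of $J$ is either $b$ or the height of a maximum of $L$. In the latter case one of the two sides of $L$ in $\Sigma$ gives a high monogon just below it. So there are high monogons near the top of $J$, and likewise low ones near the bottom.

If some regular height in $J$ has no monogon, we use it. Otherwise, since a monogon persists until its level arc meets a saddle, $J$ contains a \emph{pair}. By this we mean a high and a low monogon that either occur at the same height, or lie in one page on either side of a saddle that both level arcs meet. In the second case the corners have at least one common end. If they have exactly one, the two monogons combine at the critical height into a single disk, bounded by the two corners and an arc in the level.

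We claim that every pair in $J$ consists of two $L$-monogons whose corners together form a component of $L$. There are three other possibilities.

First, both might be $K$-monogons. As in \cite[Lemma 4.4]{Ga}, they would then guide a thinning of $K$ or show that $K$ is $1$-bridge.

Second, one might be a $K$-monogon and the other an $L$-monogon. They lie in different pages, so they occur at the same height $u$. Say the $K$-monogon is the high one. Push across the $L$-monogon and replace $b$ by $u$. This is a configuration with a smaller list.

Third, they might be $L$-monogons whose corners share at most one end. Push across both, or across the combined disk. This lowers $|L\cap T|$ throughout $J$, raises it nowhere, and creates no critical height outside $J$. Again the list is smaller. This proves the claim.

Now take a pair, and use the height of its high monogon. Any other monogon at that height forms a pair with one of the two. By the claim it is an $L$-monogon with corner on the same component of $L$. Finally, perturb the chosen heights to avoid $R$.
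\end{proof}

Fix this $F$. In the second alternative of (3), call the two points \emph{marked}. The arcs of $F\cap Q_0$ are called \emph{rungs}. By (1), no circle of $F\cap Q$ meets $L$, and each edge either lies in $C$ or consists of one rung and two stubs.

\begin{lemma}\label{lem:tight}
Let $T$ be a level of $F$.
\begin{enumerate}
\item If $f\subset Q$ is a disk cut off by edges of $T$, then each component of $f\cap Q_0$ is a disk.
\item If a rung of $T$ is inessential in $Q_0$, then its ends are marked. Moreover, $T$ has at most one trivial edge.
\item A curve of $T\cap\Sigma$ containing no marked point forms no bigon with $L$ in $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An inner boundary curve of such a component would be a component of $L$ bounding a disk in $Q$.

(2) The disk cut off by an inessential rung contains an $L$-monogon with corner on the same component of $L$. So the ends of the rung are marked. A trivial edge lying in $C$ would cut off a disk in $C$ containing a $K$-monogon. Hence every trivial edge has a rung, which is inessential by (1). There is at most one such rung.

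(3) Suppose there is a bigon. The component of $L$ through the marked points, if there is one, misses the boundary of the bigon. Being essential in $\Sigma$, it misses the whole bigon. But the bigon contains an innermost bigon between $T\cap\Sigma$ and $L$, and this is an $L$-monogon.
\end{proof}

So the results of section~\ref{sec:sch} apply to every level of $F$.

\begin{lemma}\label{lem:circles}
After an isotopy that fixes $K\cup R$ and only removes circles of intersection, no circle in which $F$ meets a page bounds a disk in that page, or a disk in $F$ without vertices.
\end{lemma}

\begin{proof}
Suppose some circle bounds a disk in its page, and take one that is innermost there. By Corollary~\ref{cor:curve}, applied to the circle or a parallel copy, it bounds a disk in $F$ without vertices. This disk contains no point of $L$, since such points have stubs, and so it meets the pages only in circles. The two disks bound a ball in $E$. The ball misses $R$, which is attached to $K$, and it misses $L$, whose components are essential in $E$. Isotoping across the ball removes circles and changes no arc of intersection. Repeat until no circle is trivial in its page.

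If a circle now bounded a disk in $F$ without vertices, then an innermost such circle would be trivial in its page, by the incompressibility of $Q$ and $S$.
\end{proof}

\begin{lemma}\label{lem:free}
$A_0\cut F$ is a union of handlebodies.
\end{lemma}

\begin{proof}
The bands of $R$ are parallel into the level of $F$ in their interval, so drilling them from $E\cut F$ leaves handlebodies.

Next remove a thin neighborhood of $C$. The surface $C\cut Z_0$ consists of annuli, each with one boundary component in $L$. Cut these annuli along $F$. By Proposition~\ref{prop:position}(1), a piece that meets $L$ is either a disk meeting $L$ in one arc or an annulus with one boundary component in $L$. Removing it does not change the homeomorphism type. The other pieces are properly embedded, and they are incompressible by Lemma~\ref{lem:circles}. So $X\cut F$ is a union of handlebodies, where $X$ is the exterior of $K\cup R\cup C$.

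Finally, $S$ is incompressible in $X$, so by Lemma~\ref{lem:circles} the surface $S\cut F$ is incompressible in $X\cut F$. Cutting along it gives handlebodies, and $A_0\cut F$ is a union of some of them.
\end{proof}

\section{Eliminating small blocks}\label{sec:blocks}

\subsection{Closed sets of rungs}

Put $F_0=F\cap A_0$. A set $Z$ of rungs is \emph{closed} if every rung not in $Z$ is essential both in $Q_0\cut Z$ and in $F_0\cut Z$. If $Z$ is closed, then by Lemma~\ref{lem:circles} a disk component of either of these surfaces is disjoint from the other surface. Let $A(Z)$ be obtained from $A_0$ by drilling the rungs in $Z$ and cutting along all these disk components.

The complement of $A(Z)$ is connected. The manifold $A(Z)\cut F$ is obtained from $A_0\cut F$ by cutting along disks, so it is a union of handlebodies. The surface $F(Z)=F\cap A(Z)$ has no disk component.

\begin{lemma}\label{lem:cost}
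There is a closed set $Z$ such that $A(Z)$ is obtained from $A_0$ by cutting along disks. If $Z$ is closed and $e\notin Z$ is a rung, then there is a closed $Z'\supset Z\cup\{e\}$ such that $A(Z')$ is obtained from $A(Z)$ by drilling one arc and cutting along disks. Both statements are up to isotopy.
\end{lemma}

\begin{proof}
Start with the empty set, or with $Z\cup\{e\}$ after drilling $e$. As long as some remaining rung is inessential in one of the two cut surfaces, add an outermost such rung to the set. It is boundary-parallel along the disk that it cuts off, so drilling it and cutting along that disk does not change the manifold up to isotopy. When the set is closed, cut along the remaining disk components.
\end{proof}

The closures of the components of $F-F(Z)$ are the \emph{blocks}. Each component of $F\cap W$ and each rung in $Z$ lies in a block, and the boundaries of the blocks meet $Q$ exactly in the ends of the rungs not in $Z$.

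The two marked points of a level are joined by the level arc of a monogon, which either lies in $\Sigma$ or is an inessential rung. So they lie in one block, which we call \emph{marked}. A level has at most one marked block, and a thin level has none.

\begin{lemma}\label{lem:nine}
If there is an unmarked small block, then there is one, $D$, such that the rungs not in $Z$ with an end on $\bdry D$ form at most nine classes of arcs parallel in $F(Z)$.
\end{lemma}

\begin{proof}
Work in a level $T$ containing an unmarked small block, and let $d$ be the number of disk blocks in $T$. Then $\chi(F(Z)\cap T)\ge-d$. So the components of $F(Z)\cap T$ with negative Euler characteristic carry at most $3d$ classes in all, and each annulus component carries at most one.

If there is no unmarked disk block, then $d\le1$, and an annular block meets at most five classes. Suppose there is an unmarked disk block. If $d\le3$, it meets at most nine classes. If $d\ge4$, there are at least $d-1$ unmarked disk blocks. Either one of them is adjacent to an annulus, or one of them meets at most $6d/(d-1)\le8$ classes.
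\end{proof}

\subsection{Small blocks have many outgoing rungs}

This is where the extremal choice of $R$ is used.

\begin{lemma}\label{lem:exits}
Let $D$ be a small block. Some curve of $F\cap\Sigma$ in $D$ contains at least $(n+3)/2$ ends of rungs not in $Z$.
\end{lemma}

\begin{proof}
First, $D$ contains a vertex. Otherwise it contains no point of $L$, and a component of $\bdry D$ is a circle of $F\cap S$. By Corollary~\ref{cor:curve} this circle bounds a disk in $F$ without vertices, contrary to Lemma~\ref{lem:circles}.

Choose a vertex $x\in D$ as in Lemma~\ref{lem:three}. An edge at $x$ is internal unless it has a rung not in $Z$. Let $f$ be a disk component of $Q$ cut along the internal edges at $x$. By Lemma~\ref{lem:tight}(1), the components of $f\cap Q_0$ are disks cut from $Q_0$ by rungs of $Z$. As $Z$ is closed, every rung in $f$ belongs to $Z$. So $f$ misses $\bdry D$, and by Lemma~\ref{lem:sch} there is at most one such $f$.

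The internal edges at $x$ fill at most three bands. If $f$ exists, discard one edge of $\bdry f$. The remaining edges fill at most four bands and cut no disk from $Q$, so they form a band system. By the choice of $R$, there are at most $|Z_0|+1$ internal edges at $x$. By \eqref{eq:hyp}, the number of other edges at $x$ is at least
\[
k-|Z_0|-1=n+k+\chi(Q)-1\ge n+3 .
\]

Let $\Delta\subset D$ be the component of $F\cap W$ containing $x$. Each of these edges runs from $x$ along a stub to a point of $\bdry\Delta\cap\bdry D$, which is an end of a rung not in $Z$. Since $D$ is planar and $\Delta$ is connected, each component of $\bdry D$ meets at most one component of $\bdry\Delta$. So these points lie on at most two curves of $F\cap\Sigma$.
\end{proof}

\subsection{Counting the steps}

Begin with the closed set given by the first statement of Lemma~\ref{lem:cost}. As long as there is an unmarked small block, perform the following \emph{step}. Choose $D$ as in Lemma~\ref{lem:nine}, and use Lemma~\ref{lem:cost} to add one rung from each of its classes. At most nine arcs are drilled. As the new set is closed, it contains every rung that had an end on $\bdry D$.

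\begin{lemma}\label{lem:steps}
There are at most $35$ steps.
\end{lemma}

\begin{proof}
Divide the rungs that are essential in $Q_0$ into \emph{families} of rungs parallel in $Q_0$. A closed set contains either all or none of a family.

A family in an annulus component of $Q_0$ is called \emph{annular}, and its \emph{sides} are the two boundary curves of that component. Any other family spans a rectangle in $Q_0$, possibly degenerate, and its \emph{sides} are the two arcs in which the rectangle meets $L$. There are at most $3n$ non-annular families. A rung with an end on a side of a family either belongs to that family or is inessential in $Q_0$.

To the $i$th step assign a curve $c_i\subset D$ given by Lemma~\ref{lem:exits}. It has no marked point, so by Lemma~\ref{lem:tight}(3) it forms no bigon with $L$. As it meets $L$, it is essential in $\Sigma$. After the step, every rung with an end on $c_i$ is in $Z$, so the curves $c_i$ are distinct. They are disjoint, and $\Sigma$ has total genus at most $5$. Hence there are at most $12$ steps for which $c_i$ is not isotopic in $\Sigma$ to an earlier curve.

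Consider any other step. Then $c=c_i$ cobounds an annulus $B\subset\Sigma$ with an earlier curve $c'$. Take a family that is not in $Z$ before this step. Its sides miss $c'$, because a rung with an end on $c'$ is already in $Z$, and is essential by Lemma~\ref{lem:tight}(2).

Since $c$ forms no bigon with $L$, every arc of $L$ that enters $B$ from $c$ reaches $c'$ before it returns to $c$. It follows that a closed side misses $c$. It also follows that a side which is an arc meets $c$ at most twice: from the middle one of three such points, the side would enter $B$ and reach $c'$.

So the rungs of Lemma~\ref{lem:exits} lie in non-annular families, and each family accounts for at most four of their ends on $c$. The step therefore adds at least $(n+3)/8$ non-annular families to $Z$. This can happen at most $23$ times.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Let $A=A(Z)$ for the final set $Z$. At most $9\cdot35=315$ arcs have been drilled from $A_0$. With \eqref{eq:A0}, this gives the two inequalities. We have seen that $A$ has connected complement and satisfies Definition~\ref{def:annular}(1).

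Let $T$ be a level of $F$. We may assume that it meets $A$. It is divided into blocks and components of $F(Z)$, and its only possible small block is the marked one.

Suppose $T$ has no disk block. Then all the pieces are annuli with parallel cores. Either they are good, or every block is small. In the latter case $T$ is thick and has a single block, so $A\cap T$ is a single annulus, which one arc cuts into a disk.

Suppose $T$ has a disk block. Then $T$ is thick, and all its other pieces are annuli except for one piece $P$ with $\chi(P)=-1$. The annular blocks are good. So an annulus of $A\cap T$ that is not good has both boundary curves on the disk block or on $P$. If $P\subset A$, there is no such annulus, and two arcs cut $P$ into a disk. If $P$ is a block, then $P$ and the disk have at most four boundary curves together. So there are at most two such annuli, and two arcs suffice again.
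\end{proof}

\section{Handlebodies glued along annuli}\label{sec:annuli}

A non-empty union of levels divides $M$ into two solid tori and some copies of $T^2\times I$. We call these the \emph{regions}. The core of a good annulus in the boundary of a region is homotopically non-trivial in that region.

\begin{lemma}\label{lem:annuli}
Let $A\subset M$ be a compact $3$-dimensional submanifold with connected complement. Suppose that a union of levels $F'$ meets $A$ in good annuli and cuts it into handlebodies. Then $\theta(A)\le2\gen(A)+2$.
\end{lemma}

\begin{proof}
Discard the components of $A$ that miss $F'$, since they are handlebodies. Now every piece of $A\cut F'$ has a good annulus in its boundary, so no piece is a ball. Euler characteristic is additive under gluing along annuli. Hence at most $\gen(A)$ pieces have genus greater than $1$.

In a solid torus piece, the annuli are parallel and are not meridional. Call the piece \emph{simple} if they are longitudinal. A solid torus piece in a region $T^2\times I$ is simple, because the core of a good annulus is primitive in $H_1(T^2\times I)$.

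Each of the two solid torus regions contains at most one non-simple solid torus piece. For if there were two, we could join them by a thickened annulus in an outer collar of the region. This would give a Seifert fibered space over the disk with two exceptional fibers, inside a solid torus. Such a space has incompressible boundary, so it lies in a ball. But its fiber is the core of a good annulus. In all, at most $\gen(A)+2$ pieces are not simple.

Let $G$ be the graph whose vertices are the pieces and whose edges are the annuli. Then $b_1(G)\le b_1(A)\le\gen(A)$. Call the non-simple pieces roots, and choose one root in each component of $G$ that has none. Take a spanning forest of $G$ with exactly one root in each tree. It omits at most $b_1(G)+\gen(A)+2$ edges.

Gluing a solid torus to a handlebody along an annulus that is longitudinal in the solid torus does not change the handlebody. So gluing along the forest, working outward from the roots, gives handlebodies. Drill a spanning arc from each omitted annulus. The remaining gluings are then along disks, and produce handlebodies.
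\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:end}]
Put $\gamma=\gen(A)$, and cut $A$ along the thin levels of $F$. We claim that at most $\gamma$ of the pieces fail to be handlebodies.

A component of $A$ that misses the thin levels is a single piece. If it is not a handlebody, it contributes at least $1$ to $\gamma$. Consider a component $A_1$ that meets them. Each of its pieces $X$ has a good annulus in its boundary, so $X$ lies in no ball of its region. The complement of $X$ in $M$ is connected, so $\bdry X$ is connected, and it is not a sphere. If $\bdry X$ is a torus, then it compresses in the region, and $X$ is a solid torus. So all the pieces of $A_1$ have $\chi\le0$, and those that are not handlebodies have $\chi\le-1$. Their number is at most $-\chi(A_1)<\gen(A_1)$. This proves the claim.

Let $F'$ consist of all the thin levels of $F$, together with those thick levels that meet a piece which is not a handlebody. Each piece meets at most one thick level, so $F'$ has at most $\gamma$ thick levels. By Definition~\ref{def:annular}(1), $A\cut F'$ is a union of handlebodies.

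In each thick level of $F'$, drill the arcs given by Definition~\ref{def:annular}(3), and cut along the resulting disks. We have drilled at most $2\gamma$ arcs. The result $A'$ satisfies the hypotheses of Lemma~\ref{lem:annuli}, and $\gen(A')\le3\gamma$. Therefore
\[
\theta(A)\le2\gamma+\theta(A')\le2\gamma+6\gamma+2 . \qedhere
\]
\end{proof}

\end{document}
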